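# Ribbon concordance does not decrease simplicial volume and is well-founded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a knot $J$ is ribbon concordant to a knot $K$, then the simplicial volume of $J$ is at most that of $K$. We also prove that every descending chain of ribbon concordances stabilizes. This answers two questions asked by Gordon in 1981, for all knots.

## 1. Introduction

Embedded Morse theory asks which critical points of the height function on an embedded cobordism can be removed. Borodzik and Powell [BP] prove rearrangement and cancellation theorems, and point out that cancellation is obstructed in codimension two. The basic case is a concordance in $S^3\times[0,1]$ from a knot $J$ to a knot $K$. If there is one without local maxima, then $J$ is *ribbon concordant* to $K$. We write $J\le K$ and call $J$ a *predecessor* of $K$.

Let $X_K$ be the exterior of $K$ and $\|X_K\|$ its simplicial volume. If $v_3$ is the volume of the regular ideal tetrahedron, then $v_3\|X_K\|$ is the total volume of the hyperbolic JSJ pieces of $X_K$ [Th, So]. Gordon [Go] conjectured that $\le$ is a partial order, and Agol [Ag] proved this. Gordon also asked:

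* **[Go, Question 6.4]** Does $J\le K$ imply $\|X_J\|\le\|X_K\|$?
* **[Go, Question 6.2]** Is every sequence $K_1\ge K_2\ge\cdots$ eventually constant?

The best previous results concern fibered knots. Agol and Ren [AR] answered both questions positively when $K$, respectively $K_1$, is fibered. Baldwin and Sivek [BS] and Baldwin, Hanselman and Sivek [BHS] showed that any knot $K$ has finitely many *fibered* predecessors. They also bounded the simplicial volumes of these in terms of the genus and arc index of $K$.

We answer both questions in general.

**Theorem A.** *If $J\le K$, then $\|X_J\|\le\|X_K\|$.*

**Theorem B.** *A knot has only finitely many predecessors of any given simplicial volume. Every sequence $K_1\ge K_2\ge\cdots$ is eventually constant.*

Thus a concordance along which volume drops must have a local maximum. Moreover, every knot lies above a minimal knot, so every concordance class contains one. We do not settle the stronger question [BS, Question 1.1] of whether the set of all predecessors of a knot is finite.

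Theorem A follows from a statement about groups. A *nonsingular extension* of a group $\pi$ is a group
$$G=\langle \pi,t_1,\dots,t_m\mid w_1,\dots,w_m\rangle$$
for which the matrix of exponent sums of the $t_i$ in the $w_j$ has nonzero determinant.

**Theorem C.** *Let $X$ be a knot exterior and $G$ a nonsingular extension of $\pi_1X$. There is a bounded class $\beta\in H^3_b(G;\mathbb R)$ with $\|\beta\|\le v_3$ whose pullback to each hyperbolic JSJ piece of $X$ is the bounded volume class of that piece.*

**The idea.** Unitary representations extend over nonsingular extensions. This fact underlies the work of Gordon and Agol, but it does not apply to a hyperbolic holonomy $\rho$.

We observe that, for a large prime $p$ and suitable $n$, the representation $\mathrm{Sym}^{n-1}\rho$ is congruent modulo $p$ to a signed permutation representation, which is unitary. If we allow the relators to fail by matrices of rank $o(n)$, this congruence places the two representations on one irreducible variety, in which unitary points are Zariski dense. So generic small perturbations of $\mathrm{Sym}^{n-1}\rho$ extend. Finally, the normalized volume cocycle of $\mathrm{GL}_n(\mathbb C)$ does not detect errors of rank $o(n)$.

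Sections 2–6 prove Theorems C and A. Sections 7–8 prove Theorem B.

## 2. Preliminaries

We use the following theorem of Gerstenhaber and Rothaus [GR].

**(GR)** *A system of $m$ equations in $m$ unknowns with coefficients in $U(n)$, whose exponent-sum matrix is nonsingular, has a solution in $U(n)$.*

Let $W$ be the exterior of a ribbon concordance from $J$ to $K$. Its boundary is $X_J\cup (T^2\times I)\cup X_K$. It is obtained from $X_J\times I$ by attaching $m$ one-handles and $m$ two-handles, and $H_*(W,X_J)=0$ [Go]. Hence $\pi_1W$ is a nonsingular extension of $\pi_1X_J$, and $\pi_1X_K\to\pi_1W$ is onto. These are the only properties of $W$ that we use.

The JSJ graph of a nontrivial knot exterior is a tree, rooted at the piece containing the boundary. The part below each JSJ torus is again a nontrivial knot exterior. Each piece is hyperbolic, a torus knot exterior, a cable space or a composing space [Bu]. In the three Seifert cases its group is
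$$\langle c_1,\dots,c_s,x_1,\dots,x_l,h\mid h\text{ central},\ x_j^{a_j}=h^{b_j},\ c_1\cdots c_sx_1\cdots x_l=1\rangle. \tag{1}$$
Here $(s,l)$ is respectively $(1,2)$, $(2,1)$, or $(s,0)$ with $s\ge3$. The peripheral subgroups are the $\langle c_j,h\rangle$.

A finite quotient $\pi_1M\to\Phi$, or the corresponding cover $\widetilde M$, is *$q$-characteristic* if its kernel meets each peripheral subgroup $P\cong\mathbb Z^2$ in $qP$. The use of such quotients goes back to Hempel [He].

**Lemma 2.1.**

(a) *Let $M$ be a Seifert piece and $p\ge7$ a prime. There is a $p$-characteristic quotient $\Phi$ with $|\Phi|\ge2p^2$ such that $\widetilde M$ is a circle bundle and $\dim H^2(\widetilde M;\mathbb F_p)\le C_M|\Phi|/p$. The constant $C_M$ is independent of $p$.*

(b) *Let $M_v$ be finitely many cusped hyperbolic manifolds. Their holonomies $\rho_v$ can be defined over a number field $\mathbb K\subset\mathbb C$ having infinitely many unramified primes $\mathfrak p\mid p$ with the following properties. Each $\rho_v$ is $\mathfrak p$-integral, and its reduction is a $p$-characteristic quotient $\Phi_v$ with $|\Phi_v|\ge 2p^2$. Along these primes,*
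$$\dim H^2(\widetilde M_v;\mathbb F_p)/|\Phi_v|\to0.$$

*Proof.* (a) Killing $h$ and the $c_j^p$ in (1) gives a cocompact Fuchsian group, since $p\ge7$. Take a torsion-free subgroup of finite index, and then the mod $p$ homology cover of the corresponding closed surface. This gives covers $M_1\to M_0\to M$. Both $M_0$ and $M_1$ are circle bundles, with peripheral subgroups conjugate to the $\langle c_j^p,h\rangle$.

Filling along the lifts of the $c_j^p$ gives closed circle bundles. The one obtained from $M_1$ is pulled back from the one obtained from $M_0$, so its Euler number is divisible by $p$. Hence some homomorphism $\pi_1M_1\to\mathbb Z/p$ kills all lifts of the $c_j^p$ and sends $h$ to $1$.

The normal core in $\pi_1M$ of its kernel defines a $p$-characteristic quotient $\Phi$ of order at least $p^5$. The cover $\widetilde M$ is a circle bundle over a surface with boundary, and this surface covers the base orbifold of $M$ with degree $|\Phi|/p$. This gives the bound.

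(b) By rigidity, we can choose a Galois number field $\mathbb K$ containing all matrix entries. We may assume that each peripheral group is conjugate over $\mathbb K$ to $\langle z\mapsto z+1,\ z\mapsto z+\tau\rangle$ for some $\tau\notin\mathbb R$.

By Chebotarev's theorem, infinitely many $\mathfrak p$ have Frobenius equal to complex conjugation. For all but finitely many of them, the data are $\mathfrak p$-integral and $\tau^p\equiv\bar\tau\not\equiv\tau$. So the reductions are $p$-characteristic. Each nontrivial element of $\pi_1M_v$ survives modulo almost all $\mathfrak p$. In particular $\Phi_v$ is eventually nonabelian, and then $|\Phi_v|\ge2p^2$.

It also follows that each normalized moment of the cellular Laplacian of $\widetilde M_v$ eventually equals the corresponding moment for the universal cover. Thus the spectral measures converge weakly. The $L^2$-Betti numbers of $M_v$ vanish [LL], so $b_2(\widetilde M_v;\mathbb Q)/|\Phi_v|\to0$.

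Finally, a cellular boundary matrix of $\widetilde M_v$ has $O(|\Phi_v|)$ rows of bounded length. By Hadamard's inequality its minors are at most $C^{|\Phi_v|}$ in absolute value. If its rank drops by $d$ modulo $p$, then $p^d$ divides a nonzero minor of maximal size. Hence $d=O(|\Phi_v|/\log p)$. ∎

## 3. The volume cocycle and perturbations of small rank

We recall Goncharov's cocycle, as extended to all configurations by Bucher, Burger and Iozzi [BBI].

Let $F_0,\dots,F_3$ be complete flags in $\mathbb C^n$, $n\ge2$, and choose vectors $f_i^j\in F_i^j\smallsetminus F_i^{j-1}$. For $(j_0,\dots,j_3)\in\{0,\dots,n-1\}^4$, consider the images of the four vectors $f_i^{j_i+1}$ in $\mathbb C^n/\sum_iF_i^{j_i}$. If they are nonzero and span a plane, they define four points of a projective line, and we take the signed volume of the ideal tetrahedron with these vertices. Otherwise we take $0$. Let $\mathcal B_n(F_0,\dots,F_3)$ be the sum of these terms, and put
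$$b_n=\frac{6}{n^3-n}\,\mathcal B_n .$$

Put $\nu(x,y)=(x^{n-1},x^{n-2}y,\dots,y^{n-1})$. Define $\mathrm{Sym}^{n-1}:\mathrm{SL}_2\to\mathrm{GL}_n$, over $\mathbb Z$, by $\mathrm{Sym}^{n-1}(g)\nu(z)=\nu(gz)$. For $\xi\in\mathbb P^1(\mathbb C)$, let $\varphi(\xi)$ be the osculating flag of the curve $\nu$ at $\xi$. The map $\varphi$ is equivariant. The following facts are proved in [BBI]:

* $b_n$ is a $\mathrm{GL}_n(\mathbb C)$-invariant alternating cocycle on the set of all flags, and $|b_n|\le v_3$.
* $b_n(\varphi(\xi_0),\dots,\varphi(\xi_3))=\mathrm{Vol}(\xi_0,\dots,\xi_3)$.

For flags in general position, exactly the terms with $\sum j_i=n-2$ occur, so $b_n$ is continuous there. Osculating flags at distinct points are in general position, by Hermite interpolation.

**Lemma 3.1.** *If $g\in \mathrm{GL}_n(\mathbb C)$ and $\operatorname{rank}(g-1)=k$, then for all flags*
$$|b_n(gF_0,F_1,F_2,F_3)-b_n(F_0,F_1,F_2,F_3)|\le48v_3\,k/n.$$

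*Proof.* Call two flags *adjacent* if they differ in exactly one dimension $d$. We first show that $|\mathcal B_n(F_0,\dots,F_3)|\le nv_3$ when $F_0$ and $F_1$ are adjacent.

In a nonzero term, the images of $f_0^{j_0+1}$ and $f_1^{j_1+1}$ are independent. Now $\dim(F_0^a+F_1^b)=\max(a,b)$ unless $a=b=d$. So independence forces $j_0=j_1=d-1$.

Fix $j_2$, and suppose the term with last index $j_3$ is nonzero. After we also divide by $f_3^{j_3+1}$, the first two vectors become dependent. Hence all terms with larger last index vanish. So there are at most $n$ nonzero terms, as claimed.

By the cocycle identity, replacing one argument of $\mathcal B_n$ by an adjacent flag therefore changes its value by at most $3nv_3$.

Choose a basis adapted to $F_0$, of which $n-k$ members span $\ker(g-1)$. Move the other $k$ members to the end by at most $k(n-k)$ adjacent transpositions, and call the resulting flag $F'$. The flags $F'$ and $gF'$ agree up to dimension $n-k$, so they are at most $k(k-1)/2$ steps apart. Hence $F_0$ and $gF_0$ are at most $2kn$ steps apart.

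Thus $\mathcal B_n$ changes by at most $6kn^2v_3$. The lemma follows from $6/(n^3-n)\le8/n^3$. ∎

## 4. From congruence to Zariski density

**Lemma 4.1.** *Let $f:V\otimes V'\to C$ be a surjection of finite-dimensional vector spaces over an infinite field, with $\dim C\le k^2$ and $k\ge1$. There are subspaces $E\subset V$ and $E'\subset V'$ of dimension at most $k$ with $f(E\otimes V'+V\otimes E')=C$.*

*Proof.* Choose $e_1,\dots,e_k\in V$ successively, with $e_i$ maximizing the rank $r_i$ of
$$f(e_i\otimes\cdot):V'\to C_i:=C/f(\langle e_1,\dots,e_{i-1}\rangle\otimes V').$$
Since $\sum r_i\le k^2$, some $r_i$ is at most $k$. Let $N$ be the kernel of the corresponding map.

For each $e\in V$ we have $f(e\otimes N)\subset f(e_i\otimes V')$ in $C_i$. Otherwise $e_i+te$ would give a larger rank for generic $t$. Take $E=\langle e_1,\dots,e_i\rangle$, and let $E'$ be a complement of $N$. ∎

Let $p$ be an odd prime and $\mathbb F=\overline{\mathbb F}_p$. Let $\mathcal O$ be the ring of Witt vectors of $\mathbb F$. It is a discrete valuation ring with residue field $\mathbb F$. Fix an embedding of its fraction field $L$ in $\mathbb C$.

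Write $\mathrm{Fr}(S)$ for the free group on $S$. We identify its $n$-dimensional representations with points of $\mathrm{GL}_n^S$.

**Proposition 4.2.** *Let $\langle S\mid R\rangle$ be a finite presentation with presentation complex $\mathcal X$. Let $A,\sigma:\mathrm{Fr}(S)\to\mathrm{GL}_n(\mathcal O)$ have the same reduction $\bar\sigma$ modulo $p$. Suppose that $\sigma$ takes values in signed permutation matrices, and that $\sigma(r)=\lambda_r\in\{\pm1\}$ for all $r\in R$. Suppose also that, for an integer $k\geq 1$,*
$$\operatorname{rank}(A(r)-\lambda_r)\le k\quad(r\in R),\qquad \dim_{\mathbb F} H^2(\mathcal X;\operatorname{Ad}\bar\sigma)\le k^2 .$$
*Then $A$ lies in an irreducible locally closed subvariety $Z\subset\mathrm{GL}_n(\mathbb C)^S$ such that:*

1. *$Z\cap U(n)^S$ is Zariski dense in $Z$;*
2. *$\operatorname{rank}(B(r)-\lambda_r)\le6k$ for all $B\in Z$ and $r\in R$.*

*Proof.* Use the Cayley transforms
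$$c_r(B)=(\lambda_rB(r)-1)(\lambda_rB(r)+1)^{-1}.$$
They are defined on an open subscheme of $\mathrm{GL}_n^S$ over $\mathcal O$ that contains the sections $A$ and $\sigma$. We work in this subscheme. Note that $c_r(B)$ has the same rank as $B(r)-\lambda_r$.

The derivative of $(c_r)_{r\in R}$ at $\bar\sigma$ is one half of the cellular coboundary
$$\operatorname{End}(\mathbb F^n)^S\to\operatorname{End}(\mathbb F^n)^R=\mathbb F^n\otimes((\mathbb F^n)^*)^R .$$
Its cokernel is $H^2(\mathcal X;\operatorname{Ad}\bar\sigma)$. Apply Lemma 4.1 to the projection onto this cokernel, obtaining $E$ and $E'$. For each $r$ choose two direct summands of $\mathcal O^n$:

* $E_r$, of rank at most $2k$, which contains the image of $c_r(A)$ and whose reduction contains $E$;
* $N_r$, of corank at most $k$, whose reduction is annihilated by the $r$-th components of the elements of $E'$.

Let $\Psi_r(B)\in\operatorname{Hom}(N_r,\mathcal O^n/E_r)$ be the map induced by $c_r(B)$, and let $\Psi=(\Psi_r)_r$. Then $\Psi(A)=\Psi(\sigma)=0$. By construction, $d\Psi$ is surjective at $\bar\sigma$.

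So $\Psi^{-1}(0)$ is smooth over $\mathcal O$ at $\bar\sigma$, and has a unique irreducible component through that point. This component contains both sections $A$ and $\sigma$. Its generic fiber is irreducible and has the smooth $L$-point $\sigma$, so it is geometrically irreducible. Extending scalars, we obtain an irreducible complex variety $Z_1$ that contains $A$ and $\sigma$, and on which $\Psi=0$. Moreover $d\Psi$ is surjective at $\sigma$ over $\mathbb C$.

We now weaken the equations so that they respect the Hermitian structure. Over $\mathbb C$, put $Q_r=N_r\cap E_r^\perp$. This subspace has codimension at most $3k$. Let $\Pi_r$ be the orthogonal projection onto it, and set
$$\Psi'_r(B)=\Pi_r\,c_r(B)|_{Q_r}\in\operatorname{End}(Q_r).$$
The map $\Psi'=(\Psi'_r)_r$ is $\Psi$ followed by a linear surjection. So it vanishes on $Z_1$ and is a submersion at $\sigma$. Let $Z$ be the unique irreducible component of $(\Psi')^{-1}(0)$ through $\sigma$. Then $A\in Z_1\subset Z$, and property 2 holds.

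The antiholomorphic involution $\theta(B)=(B(s)^{*-1})_{s\in S}$ satisfies $c_r(\theta B)=-c_r(B)^*$. It therefore preserves $(\Psi')^{-1}(0)$, and it fixes the smooth point $\sigma$. Near $\sigma$, its fixed points in $Z$ form a totally real submanifold of real dimension $\dim_{\mathbb C}Z$. Such a submanifold is Zariski dense in $Z$. The fixed points of $\theta$ are the unitary points, so property 1 holds. ∎

## 5. Symmetric powers are congruent to permutation representations

Let $X$ be a knot exterior with JSJ pieces $M_v$, at least one of them hyperbolic. Choose a finite generating set $S_v$ of each $\pi_1M_v$. We require it to contain a basis $x_{e,v},y_{e,v}$ for each adjacent JSJ torus $e$, and we require the bases on the two sides of $e$ to agree in $\pi_1X$. Then $\pi_1X=\langle S^0\mid R^0\rangle$, where $S^0=\bigsqcup S_v$. The set $R^0$ consists of relators for the pieces and the gluing relators $x_{e,v}x_{e,w}^{-1}$ and $y_{e,v}y_{e,w}^{-1}$.

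We also need a presentation whose complex is homotopy equivalent to $X$. One exists because $X$ has a two-dimensional spine. Adjoin to it the generators $S^0$, each with one defining relator. This gives a presentation $\langle S\mid R\rangle$ with $S\supset S^0$ and $\mathcal X\simeq X$.

An *$\varepsilon$-representation* is a homomorphism $B:\mathrm{Fr}(S)\to\mathrm{GL}_n(\mathbb C)$ such that each $B(r)$, $r\in R$, differs from $1$ or from $-1$ by a matrix of rank at most $\varepsilon n$. Up to signs, this is the notion of approximation used for linear sofic groups [AP].

For each hyperbolic piece, lift the holonomy to $\tilde\rho_v:\mathrm{Fr}(S_v)\to\mathrm{SL}_2(\mathbb C)$, choosing unipotent lifts of the $x_{e,v}$ and $y_{e,v}$.

**Proposition 5.1.** *For every $\varepsilon>0$ there are $n\ge2$, an irreducible variety $Z$ of $n$-dimensional $\varepsilon$-representations, and a point $A\in Z$ with the following properties. Unitary points are Zariski dense in $Z$. For every hyperbolic piece, $A|_{\mathrm{Fr}(S_v)}$ is conjugate to $\mathrm{Sym}^{n-1}\tilde\rho_v$.*

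*Proof.* Take a large prime $\mathfrak p\mid p$ as in Lemma 2.1(b). That lemma gives $p$-characteristic quotients $\Phi_v$ for all pieces. The prime $\mathfrak p$ gives an embedding $\mathbb K\subset L$. Since $L$ has the cardinality of the continuum, we can choose the embedding $L\subset\mathbb C$ to extend $\mathbb K\subset\mathbb C$. Let $n$ be a common multiple of the orders $|\Phi_v|$.

*Step 1: the pieces.* Let $M_v$ be hyperbolic. The finite group $\Phi_v\subset\mathrm{PSL}_2(\mathbb F)$ has infinitely many free orbits on $\mathbb P^1(\mathbb F)$. Choose $n/|\Phi_v|$ of them, with representative vectors $z_j\in\mathbb F^2$. Choose a lift $\tilde g\in\mathrm{SL}_2(\mathbb F)$ of each $g\in\Phi_v$.

By the Vandermonde determinant, the $n$ vectors $\nu(\tilde gz_j)$ form a basis of $\mathbb F^n$. The reduction of $\mathrm{Sym}^{n-1}\tilde\rho_v$ permutes them up to sign.

Lift this basis to $\mathcal O^n$, and let $A_v$ be $\mathrm{Sym}^{n-1}\tilde\rho_v$ written in the lifted basis. Then $A_v\equiv\sigma_v\pmod p$ for a representation $\sigma_v$ of $\mathrm{Fr}(S_v)$ by signed permutation matrices. Modulo $\pm1$, the representation $\sigma_v$ factors through $\Phi_v$, which permutes the coordinate lines freely. On each relator of $\pi_1M_v$, the representations $A_v$ and $\sigma_v$ take the same value $\pm1$.

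For a Seifert piece, let $A_v=\sigma_v$ be the sum of $n/|\Phi_v|$ copies of the regular representation of $\Phi_v$.

*Step 2: gluing.* Let $x,y$ be the basis for a torus $e$ adjacent to $v$. The matrices $\sigma_v(x),\sigma_v(y)$ generate $(\mathbb Z/p)^2$, acting freely on the coordinate lines. Choose standard basis vectors $\mathbf e_l$ representing the orbits. Let $Q_{e,v}$ and $Q^0_{e,v}$ be the matrices with respective columns
$$A_v(x^iy^j)\mathbf e_l\quad\text{and}\quad\sigma_v(x^iy^j)\mathbf e_l\qquad(0\le i,j<p,\ \ 1\le l\le n/p^2).$$
They are congruent modulo $p$, and the second is a signed permutation matrix.

In the basis $Q^0_{e,v}$, the matrix $\sigma_v(x)$ is the cyclic shift $i\mapsto i+1$. In the basis $Q_{e,v}$, the matrix $A_v(x)$ agrees with this shift except in the $n/p$ columns with $i=p-1$. The analogous statements hold for $y$, since $A_v(x)$ and $A_v(y)$ commute.

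Work outward from the root of the tree. On crossing $e$ from $v$ to a new vertex $w$, conjugate $A_w$ by $Q_{e,v}Q_{e,w}^{-1}$ and $\sigma_w$ by $Q^0_{e,v}(Q^0_{e,w})^{-1}$. We obtain congruent representations $A,\sigma$ of $\mathrm{Fr}(S^0)$, with $\sigma$ a signed permutation representation. For each $r\in R^0$ we have $\sigma(r)=\pm1$ and $\operatorname{rank}(A(r)-\sigma(r))\le n/p$.

Extend $A$ and $\sigma$ to $S$ by expressing the other generators as fixed words in $S^0$. Each $r\in R$ then becomes a fixed product of conjugates of elements of $R^0$ and their inverses. Hence $\sigma(r)=\pm1$ and
$$\operatorname{rank}(A(r)-\sigma(r))\le Cn/p,$$
with $C$ independent of $p$ and $n$.

*Step 3: the obstruction space.* Under $\operatorname{Ad}\bar\sigma$, the group $\Phi_v$ permutes the matrix units freely, up to sign. So $\operatorname{End}(\mathbb F^n)$ is a free $\mathbb F[\Phi_v]$-module. Likewise it is free over the group $(\mathbb Z/p)^2$ of each JSJ torus. The Mayer–Vietoris sequence gives
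$$\frac{\dim H^2(X;\operatorname{Ad}\bar\sigma)}{n^2}\le\sum_v\frac{\dim H^2(\widetilde M_v;\mathbb F_p)}{|\Phi_v|}+\sum_e\frac2{p^2}.$$
By Lemma 2.1, the right side tends to $0$ as $p\to\infty$. For large $p$, Proposition 4.2 therefore applies with $6k\le\varepsilon n$. ∎

## 6. Proofs of Theorems C and A

*Proof of Theorem C.* We may assume that $X$ has a hyperbolic piece. Write
$$G=\langle S,t_1,\dots,t_m\mid R,w_1,\dots,w_m\rangle.$$
For $\varepsilon=1/j$, take $n_j$, $Z_j$ and $A_j$ from Proposition 5.1.

Consider the set of $B\in Z_j$ for which the equations $w_1=\dots=w_m=1$, with coefficients given by $B$, have a solution in $\mathrm{GL}_{n_j}(\mathbb C)$. This set is constructible by Chevalley's theorem. It contains all unitary points of $Z_j$ by (GR). So it contains a nonempty Zariski open subset of $Z_j$, and is therefore dense in the Euclidean topology.

We can thus choose homomorphisms
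$$B_j:\mathrm{Fr}(S\cup\{t_1,\dots,t_m\})\to\mathrm{GL}_{n_j}(\mathbb C)$$
that kill the $w_i$, and whose restrictions to $S$ lie in $Z_j$ as close to $A_j$ as we wish. We specify how close below.

Fix a nonprincipal ultrafilter $\omega$ and a flag $F_j$ in each $\mathbb C^{n_j}$. The formula
$$\beta(g_0,\dots,g_3)=\lim_\omega\, b_{n_j}\big(B_j(g_0)F_j,\dots,B_j(g_3)F_j\big)$$
defines an invariant alternating cocycle on the free group, bounded by $v_3$.

If a word $g$ is trivial in $G$, then $B_j(g)$ differs from $\pm1$ by a matrix of rank at most $C_gn_j/j$, where $C_g$ depends only on $g$. By Lemma 3.1, replacing one $g_i$ by $gg_i$ does not change $\beta$. So $\beta$ descends to $G$.

Its class in $H^3_b(G)$ does not depend on the flags. Indeed, the cocycles defined by $(F_j)$ and $(F_j')$ differ by the coboundary of the ultralimit of the usual prism cochains. That limit is bounded, and it descends to $G$ by the same argument.

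For each hyperbolic piece, choose $\xi_v\in\mathbb P^1(\mathbb C)$ with trivial stabilizer in $\rho_v(\pi_1M_v)$. Let $F_{j,v}$ be the image of $\varphi(\xi_v)$ under the conjugation in Proposition 5.1. For $g_0,\dots,g_3\in\pi_1M_v$, represented by fixed words in $S_v$,
$$b_{n_j}\big(A_j(g_0)F_{j,v},\dots,A_j(g_3)F_{j,v}\big)=\mathrm{Vol}\big(\rho_v(g_0)\xi_v,\dots,\rho_v(g_3)\xi_v\big). \tag{2}$$
If the $g_i$ are distinct, these flags are in general position, so $b_{n_j}$ is continuous there.

Enumerate all quadruples of distinct elements, over all hyperbolic pieces. Choose $B_j$ so close to $A_j$ that, for the first $j$ quadruples, replacing $A_j$ by $B_j$ changes the left side of (2) by less than $1/j$. For quadruples with a repetition, both sides vanish by alternation, also after this replacement.

The cocycle defined by the flags $F_{j,v}$ then restricts on $\pi_1M_v$ to the right side of (2). This cocycle represents the bounded volume class of $M_v$. ∎

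*Proof of Theorem A.* Suppose $(Y,Y')$ is a finite CW pair and every component of $Y'$ has amenable fundamental group. Then $H^3_b(Y,Y')\to H^3_b(Y)$ is an isometric isomorphism [B+]. So if $M$ is a compact oriented 3-manifold bounded by tori, a class $\beta\in H_b^3(M)$ can be evaluated on the relative fundamental class, and $|\beta[M]|\le\|\beta\|\,\|M\|$. For the bounded volume class of a hyperbolic manifold, this number is its volume; see [BBI, §2].

Apply Theorem C to $G=\pi_1W$, with the pieces oriented as in $X_J$. Using the isomorphism above for the pair $(W,T^2\times I)$ gives $\beta[X_J]=\beta[X_K]$. Using it for $X_J$ relative to its boundary and JSJ tori gives $\beta[X_J]=\sum_v\beta[M_v]$. Seifert pieces have zero simplicial volume, so they contribute nothing. Hence
$$v_3\|X_J\|=\sum_{M_v\text{ hyperbolic}}\mathrm{vol}(M_v)=\beta[X_J]=\beta[X_K]\le v_3\|X_K\|.\qquad∎$$

## 7. Two bounds that hold for all predecessors

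Simplicial volume does not detect Seifert pieces or gluing maps. We control these with unitary representations. Fix $K$, and suppose that $\pi_1X_K$ has $g_K$ generators. The first bound is a variant of an inequality in [DLVW].

**Lemma 7.1.** *If $J\le K$ and $\sigma:\pi_1X_J\to U(N)$, then $\dim H^1(X_J;\mathbb C^N_\sigma)\le g_KN$.*

*Proof.* Extend $\sigma$ to $\pi_1W$ by (GR). A cocycle on $\pi_1W$ is a cocycle on $\pi_1X_J$ together with $mN$ further coordinates, subject to $mN$ linear equations. So $\dim Z^1(\pi_1X_J)\le\dim Z^1(\pi_1W)$. The latter space embeds in $Z^1(\pi_1X_K)$, which has dimension at most $g_KN$. ∎

For a flat unitary bundle on a closed oriented 3-manifold $Y$, let $\mathrm{cs}\in\mathbb R/\mathbb Z$ be the value on $[Y]$ of the Cheeger–Simons class of $c_1^2-2c_2$. We use the following standard properties [CS]:

* It is a bordism invariant of flat bundles, and it multiplies by the degree under pullback.
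* It is additive under direct sums and constant along paths of representations.
* For the line bundle defined by $\chi\in H^1(Y;\mathbb Z/D)$, it equals $(\chi\smile\delta\chi)[Y]/D$ up to a universal sign. Here $\delta$ is the Bockstein.

Write $\mathsf DM$ for the double of $M$.

**Lemma 7.2.** *For each $N$ there is a finitely generated subgroup $\mathcal C_N\subset\mathbb R/\mathbb Z$ that contains $\mathrm{cs}(\sigma)$ for all $J\le K$ and all $\sigma:\pi_1(\mathsf DX_J)\to U(N)$.*

*Proof.* Double $W$ along $T^2\times I$. The result is a homology cobordism from $\mathsf DX_J$ to $\mathsf DX_K$ built from one-handles and two-handles. By (GR), $\sigma$ extends over it. So $\mathrm{cs}(\sigma)$ is a value of $\mathrm{cs}$ on the real algebraic set $\operatorname{Hom}(\pi_1\mathsf DX_K,U(N))$. This set has finitely many components. ∎

In particular, the torsion elements of $\mathcal C_N$ have bounded order.

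## 8. Proof of Theorem B

By the Jørgensen–Thurston theorem [Th], the volumes of finite-volume hyperbolic 3-manifolds form a well-ordered set, and each is attained by finitely many manifolds.

Consider a sequence of knots of bounded simplicial volume. The number of hyperbolic pieces is bounded. After passing to a subsequence, this number is constant and the volume of each piece is nondecreasing along the sequence. This has two consequences:

* There is no infinite strictly decreasing sequence of simplicial volumes of knots.
* A sequence of knots of constant simplicial volume has a subsequence whose members all have the same hyperbolic pieces.

So the second assertion of Theorem B follows from the first. Indeed, by Theorem A the volumes in a descending chain are eventually constant. The chain then contains only finitely many knots, and it stabilizes because $\le$ is antisymmetric [Ag].

To prove the first assertion, suppose that $J_1,J_2,\ldots\le K$ are distinct nontrivial knots of equal simplicial volume. Put $X_i=X_{J_i}$. We pass to subsequences freely, and assume that all $X_i$ have the same hyperbolic pieces. Fix a prime $p\ge7$ provided by Lemma 2.1(b) for these pieces.

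Call a unitary representation of a piece *$p$-regular* if it restricts on each peripheral subgroup $P$ to a multiple of the regular representation of $P/pP$. Given $p$-regular representations of all pieces, we can take multiples of a common dimension and glue them along the tree.

### Step 1. The number of pieces is bounded

Suppose $X_i$ has $e$ JSJ tori, and hence $e+1$ pieces. Glue multiples of the regular representations of the groups $\Phi_v$ of Lemma 2.1. This gives a representation $\sigma$ of some dimension $N$.

Each torus has $\dim H^0=N/p^2$. Each piece has $\dim H^0=N/|\Phi_v|\le N/(2p^2)$. Lemma 7.1 and the Mayer–Vietoris sequence give
$$g_KN\ge\dim H^1(X_i;\sigma)\ge\frac{eN}{p^2}-\frac{(e+1)N}{2p^2}.$$
Thus $e\le2g_Kp^2+1$. We may assume that the rooted tree and the type of each piece are independent of $i$.

### Step 2. The orders of the exceptional fibers are bounded

A Seifert piece is determined by its base and the numbers $a_j$ and $b_j\bmod a_j$. So we may assume that each piece either is independent of $i$, or has an exceptional fiber whose order tends to infinity. Suppose that some piece is of the second kind.

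For such a piece $M$, number the generators in (1) so that $a:=a_l\to\infty$. The last relation in (1) reads $c_1zx_l=1$, where $z=c_2$ for a cable space and $z=x_1$ for a torus knot exterior. We construct $p$-regular representations of $M$ of bounded dimension.

Let $\Lambda\in SU(p)$ have each $p$-th root of unity as a simple eigenvalue. Fix $\zeta$ with $\zeta^p=1$. For a cable space, put $z_i=\Lambda$. For a torus knot exterior, choose a diagonal $z_i\in SU(p)$ with $z_i^{a_1}=\zeta^{b_1}$. The choices form a coset of the $a_1$-torsion subgroup of the diagonal torus. This coset has more than $p$ elements, and it becomes dense if $a_1\to\infty$. So in all cases we may assume that $z_i$ converges to a nonscalar matrix $z_\infty$.

Since $\Lambda$ has only finitely many invariant subspaces, a generic conjugate $\Lambda'$ of $\Lambda$ forms an irreducible pair with $z_\infty$. Consider the map
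$$SU(p)^2\to SU(p),\qquad(g_1,g_2)\mapsto (g_1\Lambda'g_1^{-1}\,g_2z_\infty g_2^{-1})^{-1}.$$
It is a submersion at $(1,1)$, because the cokernel of its derivative is the common centralizer of the pair in $\mathfrak{su}(p)$. Hence there is a fixed nonempty conjugation-invariant open set $\mathcal U\subset SU(p)$ that remains in the image when $z_\infty$ is replaced by $z_i$, for all large $i$.

It follows that every $x\in\mathcal U$ with $x^a=\zeta^{b_l}$ is the image of $x_l$ under a representation $\pi_1M\to SU(p)$ with these properties: $h$ maps to $\zeta$, each $c_j$ maps to a conjugate of $\Lambda$, and $z$ maps to a conjugate of $z_i$. Such $x$ exist for large $i$, since the solutions of $x^a=\zeta^{b_l}$ become dense in $SU(p)$. The direct sum over all $\zeta$ is $p$-regular of dimension $p^2$.

The pieces that are independent of $i$ have fixed $p$-regular representations. Gluing, we obtain a flat unitary bundle $\sigma_0$ on $X_i$ whose rank $N$ is independent of $i$.

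Now fix one piece $M$ of the second kind, and consider $\zeta=1$. For large $i$ the construction gives three representations $\tau_0,\tau_1,\tau_2$, in which $x_l$ has eigenvalues $\exp(2\pi\sqrt{-1}\,k_j^{(t)}/a)$ with
$$k^{(t)}=k^{(0)}+t(1,-1,0,\dots,0)\in\mathbb Z^p.$$
Their restrictions to each boundary torus are isomorphic. We may assume that $\tau_0$ was used to build $\sigma_0$. Form $\sigma_t$ by replacing one summand $\tau_0$ over $M$ by $\tau_t$.

Put $\sigma_t$ on one half of $\mathsf DX_i$ and $\sigma_0$ on the other, and call the resulting invariant $\mathrm{cs}_t\in\mathcal C_N$. The pieces and summands on which the two halves agree cancel. So $\mathrm{cs}_t$ is the invariant of the bundle $\tau_t\cup\tau_0$ on the closed Seifert manifold $\mathsf DM$.

Take the mapping cylinder of the Seifert fibration of $\mathsf DM$, and remove neighborhoods of its singular points. This is a cobordism from $\mathsf DM$ to a union of lens spaces, one for each exceptional fiber. Our bundle has trivial holonomy along the regular fiber, so it extends over this cobordism.

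Only one lens space carries a bundle that depends on $t$. Its fundamental group is $\mathbb Z/a$, generated by $x_l$. Its linking form is nondegenerate, so for some $u$ prime to $a$,
$$\mathrm{cs}_t=\text{const}+\frac ua\sum_j\big(k_j^{(t)}\big)^2 .$$
Therefore $\mathrm{cs}_2-2\,\mathrm{cs}_1+\mathrm{cs}_0=4u/a$ lies in $\mathcal C_N$. Its order is at least $a/4$, which tends to infinity. This contradicts Lemma 7.2.

We may now assume that all pieces are independent of $i$, so that only the gluing maps vary.

### Step 3. Certain intersection numbers are bounded

Let $T$ be a boundary torus of a piece $M$. Call a slope $\alpha$ on $T$ *virtual* if some finite cover of $M$ has an integral class $u\in H^1$ such that:

* $u$ vanishes on all boundary tori that do not lie over $T$;
* $u$ vanishes on all lifts of $\alpha$, but is nonzero on some torus over $T$.

These conditions persist in further finite covers.

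*The fiber slope of a Seifert piece is virtual.* In the cover of Lemma 2.1(a), at least two tori lie over $T$. Take the class dual to a vertical annulus joining two of them.

*Every slope of a hyperbolic piece is virtual.* By [CF, Theorem 1.2], there is an immersed quasi-Fuchsian surface $\Sigma$ with nonempty boundary, all of whose boundary curves are nonzero multiples of $\alpha$. Passing to a cover of $\Sigma$, assume that it is orientable and has at least three boundary curves. Geometrically finite subgroups of $\pi_1M$ are virtual retracts [Wi, CDW]. So $\Sigma$ lifts to a finite cover in which $H_1(\Sigma;\mathbb Q)$ injects. Any two boundary curves are independent in $H_1(\Sigma;\mathbb Q)$, so they lie on different tori of this cover. Take $u$ dual to $\Sigma$.

We also use the following consequence of [DLW, Proposition 4.2]. Given a finite cover of a piece, there is $q_0$ such that, for every positive multiple $q$ of $q_0$, some $q$-characteristic cover factors through the given cover.

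**Lemma 8.1.** *Fix an edge of the tree, with JSJ torus $T$. Let $\alpha'$ be a fixed virtual slope of the piece above $T$. Let $\alpha''$ be either a fixed virtual slope of the piece below $T$, or the longitude of the knot exterior below $T$. Then the intersection number $D=\Delta(\alpha',\alpha'')$ in $X_i$ is bounded independently of $i$.*

*Proof.* Choose $q$ such that every piece has a $q$-characteristic cover, factoring through the covers that exhibit the virtual slopes. Taking disjoint copies, we may assume that all these covers have the same degree $d$. Characteristic covers of tori match under every gluing map. So the two sides $X'$ and $X''$ of $T$ in $X_i$ have covers $\widetilde X'$ and $\widetilde X''$ of degree $d$, possibly disconnected. Each has $f=d/q^2$ tori over $T$.

Identify each of these tori with $T$ by scaling by $q$. Let $\eta',\eta''\in H^1(T;\mathbb Z)$ be primitive classes vanishing on $\alpha',\alpha''$ respectively. There are integral classes $u'$ on $\widetilde X'$ and $u''$ on $\widetilde X''$ with
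$$u'|_{T_j}=k'_j\eta',\qquad u''|_{T_l}=k''_l\eta''\qquad(1\le j,l\le f),$$
and with $u'$ zero over $\partial X_i$. For a virtual slope, extend its class by zero over the other pieces. For the longitude, pull back a generator of $H^1(X'')$. The vectors $k'$ and $k''$ are nonzero and independent of $i$.

Take $f$ copies of each of $\widetilde X'$ and $\widetilde X''$. Glue torus $j$ of the $l$-th copy of $\widetilde X'$ to torus $l$ of the $j$-th copy of $\widetilde X''$, and call the resulting torus $T_{jl}$. Doubling gives a cover $Y\to\mathsf DX_i$ of degree $N=fd$.

We may assume $D>1$. Write $\eta''=r\eta'+D\gamma$, where $\eta',\gamma$ is a basis of $H^1(T;\mathbb Z)$. Then $r$ is prime to $D$. Take the following integral classes:

* $rk''_lu'$ on the $l$-th copy of $\widetilde X'$;
* $k'_ju''$ on the $j$-th copy of $\widetilde X''$;
* $0$ on the second half of the double.

Across $T_{jl}$ they jump by $Dk'_jk''_l\gamma$, and there are no other jumps. So their reductions modulo $D$ are the restrictions of a class $\chi\in H^1(Y;\mathbb Z/D)$. Up to sign, $\delta\chi$ is the Mayer–Vietoris image of the classes $k'_jk''_l\gamma\in H^1(T_{jl})$. All the tori $T_{jl}$ are oriented as lifts of $T$, so
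$$(\chi\smile\delta\chi)[Y]=\pm\sum_{j,l}r(k'_jk''_l)^2=\pm rc .$$
Here $c=|k'|^2|k''|^2$ is a positive integer independent of $i$.

Push the flat line bundle $\chi$ forward to a flat $U(N)$-bundle $\mathcal E$ on $\mathsf DX_i$. Consider the principal symmetric-group cover associated with $Y\to \mathsf DX_i$, which has degree $N!$. There $\mathcal E$ splits as a sum of $N$ pullbacks of $\chi$, each by a covering of $Y$ of degree $(N-1)!$. Hence
$$N!\,\mathrm{cs}(\mathcal E)=N!\,\mathrm{cs}(\chi)=\pm N!\,rc/D .$$
This element lies in $\mathcal C_N$ and has order at least $D/(N!\,c)$. So $D$ is bounded. ∎

### Step 4. Conclusion

Let $E_v\subset X_i$ be the knot exterior formed by $M_v$ and all pieces below it. We show, by induction from the leaves and after passing to subsequences, that $E_v$ is independent of $i$ up to homeomorphism. This holds at the leaves.

Assume it for the children $w$ of $v$, and identify each $E_w$ and its pieces with a fixed model. By [GL], $E_w$ determines its knot up to mirror image and orientation. Write $\mu,\lambda$ for the meridian and longitude of that knot. There are three cases.

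*$M_v$ is a composing space.* Then $E_v$ is the exterior of a connected sum of these knots. There are finitely many possibilities.

*$M_v$ is a cable space.* Then $E_v$ is the exterior of an $(a,b)$-cable, where the winding number $a$ is fixed. The fiber slope on $\partial E_w$ is $b\mu+a\lambda$. Lemma 8.1, applied to the fiber and to $\lambda$, bounds $|b|$.

*$M_v$ is hyperbolic.* Each $\partial E_w$ carries two distinct fixed slopes that can serve as $\alpha''$. If $M_w$ is hyperbolic, take any two. Otherwise take $\lambda$ and the fiber slope of $M_w$. The latter is either $\mu$ or of the form $ab\mu+\lambda$ with $ab\ne0$, so it differs from $\lambda$. Apply Lemma 8.1 to these two slopes and to two distinct slopes $\alpha'$ of $M_v$. The four bounds leave finitely many possibilities for the gluing matrix.

This completes the induction. At the root, it shows that infinitely many $X_i$ are homeomorphic. By [GL], the knots $J_i$ are then not all distinct. This contradiction proves Theorem B. ∎
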